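\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title{Transience of the Poisson Lorentz Gas at Fixed Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a point particle moving among hard unit balls centred at the points of a Poisson process in $\R^d$. The intensity is small but \emph{fixed}, and time tends to infinity. We prove that the system has an ergodic component whose probability tends to one as the intensity tends to zero. On this component the particle travels at least diffusively for every $d\ge2$, and it escapes to infinity for $d\ge3$. The proof induces on a family of traps made of nearly head-on collisions. The induced system passes mass from trap to trap through \emph{holes}, and the sequence of traps is exactly a reversible Markov chain whose conductances are the measures of the holes.
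\end{abstract}
\maketitle

\section{Introduction}
In a Lorentz gas a particle moves with unit speed and is reflected elastically by fixed convex scatterers. For a planar periodic configuration with finite horizon, the motion converges to Brownian motion by the work of Bunimovich and Sinai \cite{BS}. Periodicity reduces that problem to a billiard on a compact table. No such reduction exists for the standard disordered model, in which the scatterers are balls centred at Poisson points.

The Poisson model is well understood when the intensity $\rho$ is sent to zero. Gallavotti \cite{Ga}, Spohn \cite{Sp} and Boldrighini, Bunimovich and Sinai \cite{BBS} derived the linear Boltzmann equation, which describes a bounded number of collisions. In dimension three, Lutsko and T\'oth \cite{LT} obtained Brownian motion for up to $o((\rho|\log\rho|)^{-2})$ collisions. At a fixed intensity one expects the particle to move a distance of order $\sqrt t$ in time $t$, and to be transient if $d\ge3$. To our knowledge, neither transience nor either half of the estimate $\sqrt t$ has been proved at any fixed intensity. The particle may return to scatterers that it has met before, and over an infinite time these returns cannot be discarded as rare.

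Our argument has a parallel in the treatment of metastable intermittent maps by Bahsoun and Vaienti \cite{BV}, which builds on \cite{GHW}. They induce away from the region where hyperbolicity degenerates. The induced system consists of two pieces which exchange mass through holes, and the weights of the pieces are fixed by a balance between the measures of the holes. Kac's formula then carries the conclusion back to the original map.

In this paper we also induce, but with infinitely many pieces. We prove that at small fixed intensity, outside an event of small probability, the Poisson Lorentz gas is ergodic, is at least diffusive, and is transient if $d\ge3$ (Theorem \ref{main}). We do not prove a diffusive upper bound. In particular, the central limit theorem at fixed intensity is not settled here.

Let us compare this with other work on infinite times without periodicity. Lenci \cite{Le1,Le2} proved, for planar gases with finite horizon, that recurrence implies ergodicity and that it is topologically typical. Recurrence of random Lorentz tubes is proved in \cite{CLS}, and local perturbations of periodic gases are treated in \cite{DSV}. Loss of memory for deterministic walks in random environments is studied in \cite{AL,DL}. The billiards in these papers satisfy uniform geometric bounds. Electrical networks were used to prove transience of random labyrinths in \cite{GMV}, but there the particle is scattered at random at some of the sites.

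Two features separate our situation from that of \cite{BV}. First, the balls overlap and the free path is unbounded, so we have no Lasota--Yorke inequality or growth lemma. We replace them by a symbolic criterion which decides when two pieces of orbit can be glued. Second, our holes do not shrink, and an approximate Markov description would not survive an infinite time. We obtain an exact one by inducing on sets with product structure, as in \cite{Yo}, and removing the remaining dependence by auxiliary randomness, as in \cite{Be,La}. These sets are chosen so that time reversal maps each of them to itself. This makes the balance between the holes exact.

Section 2 contains the hyperbolic estimates for a fixed configuration. In section 3 we introduce the Poisson gas and its induced system, and we identify the Markov chain. Section 4 states the main result and the strategy of the proof, which is carried out in section 5. Ergodicity is proved in the Appendix.

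\medskip
\noindent{\bf Notation.} We fix $d\ge2$. The closed unit ball centred at $c$ is $B(c)$. The parameter $\ell$ is always assumed large in terms of $d$, and
$$\rho=\ell^{-1},\qquad \kappa=\ell^{-1/2},\qquad \Lambda=\ell^{1/100}.$$
Positive constants $c_d,C_d$ depend only on $d$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may also depend on $\ell$, but never on the configuration or on the words considered.

\section{Words of a fixed configuration}
\subsection{The billiard and its words}
Let $\omega\subset\R^d$ be a locally finite set of \emph{centres}. A \emph{state} is a triple $(c,q,v)$, where $c\in\omega$, the point $q\in\partial B(c)$ lies in no other ball, $|v|=1$ and $v\cdot(q-c)>0$. The billiard map $T$ sends a state to the state at the next collision. Both $T$ and time reversal preserve the Liouville measure $d\mu=v\cdot(q-c)\,dq\,dv$.

A \emph{word} is a finite or infinite sequence of centres in which consecutive letters differ. For $w=c_0\dots c_n$ with $n\ge1$, let $m(w)$ be the measure of the set of states whose itinerary begins with $w$. If $\bar w$ is the reversed word, then $m(\bar w)=m(w)$.

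A \emph{path} of $w$ consists of points $q_k\in B(c_k)$, vectors $|v_k|\le1$ and numbers $\tau_k,\lambda_k\ge0$ such that
\begin{equation}\label{path}
\begin{aligned}
q_{k+1}-q_k&=\tau_kv_k,& \tau_k(1-|v_k|)&=0&&(0\le k<n),\\
v_k-v_{k-1}&=\lambda_k(q_k-c_k),&\quad \lambda_k(1-|q_k-c_k|)&=0&&(0<k<n).
\end{aligned}
\end{equation}
Note that $\lambda_k=|v_k-v_{k-1}|$. Every billiard orbit is a path of its itinerary. A general path may cross other balls, or pass through its own without turning. Paths exist with any prescribed ends $q_0\in B(c_0)$, $q_n\in B(c_n)$, because \eqref{path} are the Kuhn--Tucker conditions for minimising $\sum|q_{k+1}-q_k|$. Shortest paths through convex sets were used in billiards in \cite{BFK}.

We use the following terms.

\smallskip
\noindent{\bf (A1)} An \emph{edge} is a pair of centres $a,b$ with $|a-b|\ge\ell$ such that no other centre is within distance $2$ of the segment $[a,b]$. A segment from $B(a)$ to $B(b)$ then meets no other ball.

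\noindent{\bf (A2)} An interior index $k$ of a word is \emph{sharp} if $|c_{k\pm1}-c_k|\ge\ell$ and the angle $c_{k-1}c_kc_{k+1}$ is at most $150^\circ$. Every path then has $\lambda_k\ge1/2$ and $\tau_{k-1},\tau_k\ge\ell-2$. The index $k$, or the triple $c_{k-1}c_kc_{k+1}$, is \emph{clean} if in addition $c_{k-1}c_k$ and $c_kc_{k+1}$ are edges. We allow $c_{k-1}=c_{k+1}$.

\noindent{\bf (A3)} Put $J_k(0)=[k-1,k+1]$. For $r\ge1$ put $J_k(r)=[i-1,j+1]$, where $i$ and $j$ are the $r$-th sharp indices strictly before and after $k$, if they exist. Call $k$ \emph{$0$-certified} if it is clean. For $r\ge1$, call it \emph{$r$-certified} if $J_k(r)$ has at most $\Lambda^r$ indices and every path of the subword indexed by $J_k(r)$ has two properties: $\lambda_k,\tau_{k-1},\tau_k\ge\Lambda^{-r}$, and for $j=k-1,k$ the segment $[q_j,q_{j+1}]$ meets no ball other than $B(c_j)$ and $B(c_{j+1})$. We say that $k$ is \emph{certified in} an interval $I$ if it is $r$-certified for some $r$ with $J_k(r)\subset I$.

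\noindent{\bf (A4)} A \emph{block} is a word $c_0\dots c_n$, $n\ge1$, which begins and ends with an edge and whose interior indices are all certified in $[0,n]$.

\smallskip
The intervals $J_k(r)$ increase with $r$. Hence an index certified in $I$ and in $I'$ is certified in $I\cap I'$. If a block $u$ ends with $ab$, a block $v$ begins with $bc$, and $abc$ is clean, then gluing them at $b$ gives a block $uv$. Products of blocks are always understood in this sense.

\subsection{Comparing two paths}
Take two paths of $c_0\dots c_n$, mark the second with primes, and write $\delta q_k=q_k-q_k'$ and $\delta v_k=v_k-v_k'$. Put
$$Q_k^-=\delta q_k\cdot\delta v_{k-1},\qquad Q_k^+=\delta q_k\cdot\delta v_k.$$
This is a nonlinear version of the monotone quadratic form of billiard theory, see \cite{LW}.

\begin{lemma}\label{LeQ}
We have
\begin{equation}\label{mono}
Q_k^+-Q_k^-\ge\tfrac12(\lambda_k+\lambda_k')|\delta q_k|^2,\qquad
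Q_{k+1}^--Q_k^+\ge\tfrac12(\tau_k+\tau_k')|\delta v_k|^2 .
\end{equation}
\begin{enumerate}
\item If $[k,n)$ contains $r$ sharp indices, then $Q_k^-\le4\kappa^r$. If $(0,k]$ contains $r$ sharp indices, then $Q_k^+\ge-\kappa^r|Q_0^+|\ge-4\kappa^r$.
\item Suppose that $q_n=q_n'$ and $|c_1-c_0|\ge\ell$. Let $a_k$ be the number of sharp indices in $(0,k)$. Then for $0<k<n$,
$$\tau_{k-1}|\delta v_{k-1}|^2+\lambda_k|\delta q_k|^2+\tau_k|\delta v_k|^2\le2\kappa^{a_k}|\delta q_0|^2 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
If $|e|=1\ge|e'|$, then $e\cdot(e-e')\ge\frac12|e-e'|^2$. Together with \eqref{path} this gives \eqref{mono}. So the sequence $Q_0^+,Q_1^-,Q_1^+,\dots,Q_n^-$ is nondecreasing, and its terms are bounded by $4$ in modulus. At a sharp index,
$$Q_{k+1}^--Q_k^-\ge\tfrac12|\delta q_k|^2+(\ell-2)|\delta v_k|^2\ge\kappa^{-1}|Q_k^+|.$$
If $Q_k^-\ge0$, it follows that $Q_k^-\le Q_k^+\le\kappa Q_{k+1}^-$. Iteration proves the first half of (1), and the second follows by reversing the word.

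In (2) we have $Q_n^-=0$, so all the terms are nonpositive. Thus $|\delta v_0|^2\le|Q_0^+|\le|\delta q_0||\delta v_0|$, whence $|Q_0^+|\le|\delta q_0|^2$. By \eqref{mono} the left side in (2) is at most $2|Q_{k-1}^+|$, and (1) applies.
\end{proof}

\subsection{The measure of a block}
Let $w=c_0\dots c_n$ be a block, $x\in B(c_0)$ and $y\in B(c_n)$. Every path of $w$ has all $\lambda_k,\tau_k$ positive. By \eqref{mono}, the path with ends $x,y$ is unique. Let $L_w(x,y)$ be its length. The second variation of the length is
\begin{equation}\label{form}
\sum_{k=1}^{n-1}\lambda_k|\xi_k|^2+\sum_{k=0}^{n-1}\frac{|\Pi_k(\xi_{k+1}-\xi_k)|^2}{\tau_k},
\end{equation}
where $\Pi_k$ is the projection onto $v_k^\perp$, and $\xi_k$ is tangent to $\partial B(c_k)$ at $q_k$ for $0<k<n$. Let $M$ be the matrix of this form for $\xi_0=\xi_n=0$. It is positive definite, so the path depends smoothly on $(x,y)$. Define
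\begin{equation}\label{gw}
K_w=\partial_x^2L_w=-\partial_xv_0,\qquad
g_w=\frac{1}{\det M}\prod_{k=1}^{n-1}\frac{\lambda_k^2}{4}\prod_{k=0}^{n-1}\tau_k^{1-d}.
\end{equation}

\begin{lemma}\label{Leg}
For every block $w$:
\begin{enumerate}
\item $m(w)=\displaystyle\int_{\partial B(c_0)}\int_{\partial B(c_n)}g_w(x,y)\,\big(v_0\cdot(x-c_0)\big)_+\big(v_{n-1}\cdot(c_n-y)\big)_+\,dy\,dx$.
\item $0\le K_w\le(\ell-2)^{-1}$, and $\log g_w$ and $K_w$ are Lipschitz on $B(c_0)\times B(c_n)$ with constant $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (A3), the path is a billiard orbit exactly when both scalar products in the formula are positive. Let $\theta_k$ be the angles of incidence, so that $\cos\theta_k=\lambda_k/2$ for $0<k<n$. The mixed second derivative $N_k$ of $|q_{k+1}-q_k|$ along the two spheres satisfies $|\det N_k|=\cos\theta_k\cos\theta_{k+1}\tau_k^{1-d}$, and $d\mu=|\det N_0|\,dq_0\,dq_1$. The matrix $M$ is block tridiagonal with off-diagonal blocks $N_k$. The formula for the corner minor of $M^{-1}$ gives $|\det\partial_yq_1|=\prod_{k=1}^{n-1}|\det N_k|/\det M$. Changing variables from $q_1$ to $y$ proves (1).

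(2) The index $k$ is $r$-certified for some $r\le a_k$. Therefore
\begin{equation}\label{lower}
\lambda_k,\tau_{k-1},\tau_k\ge\tfrac12\Lambda^{-a_k},\qquad \#\{0<k<n:a_k=a\}\le\Lambda^a .
\end{equation}
For the second bound, note that if the set has more than one element, then it contains an index $k$ which is not sharp, and it lies in the interval which certifies $k$.

Move $x$ with unit speed and put $\eps_k=(\kappa\Lambda)^{a_k/2}$. By Lemma \ref{LeQ}(2) and \eqref{lower}, the derivatives of $q_k,v_{k-1},v_k$ are $O(\eps_k)$. Since $a_{k+1}-a_k\in\{0,1\}$, so are those of $\lambda_k,\tau_{k-1},\tau_k$. Use orthonormal frames of the tangent planes which are parallel along the motion. The coefficients of \eqref{form} which involve $\xi_k$ then have derivatives $O(\Lambda^{2a_k}\eps_k)$. Since $M\ge\operatorname{diag}(\lambda_k)$, the $(k,j)$ block of $M^{-1}$ has norm at most $(\lambda_k\lambda_j)^{-1/2}$. The derivative of $\log\det M$ is $\operatorname{tr}(M^{-1}\dot M)$, so
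$$|\partial_x\log g_w|\lesssim1+\sum_k\Lambda^{3a_k}\eps_k\lesssim\sum_{a\ge0}(\Lambda^{9/2}\kappa^{1/2})^a\lesssim1 .$$
The reversed word gives the same bound in $y$.

The value of the form $K_w$ at a unit vector $\xi_0$ is the minimum of \eqref{form} over $\xi_1,\dots,\xi_{n-1}$, with $\xi_n=0$. Hence $0\le K_w\le1/\tau_0$. The minimiser is $\xi_k=\partial_xq_k\,\xi_0=O(\eps_k)$. Whether we move $x$ or $y$, Lemma \ref{LeQ}(2) and \eqref{lower} show that the coefficients which involve $\xi_k$ have derivatives $O(\Lambda^{3a_k})$. So the derivative of the minimum is $O(1+\sum_k\Lambda^{3a_k}\eps_k^2)=O(1)$.
\end{proof}

\begin{proposition}\label{prop1}
For products of blocks:
\begin{enumerate}
\item $m(uv)\approx m(u)m(v)$.
\item If $w$ is a product of at least $k\ge1$ blocks, then
$$\left|\log\frac{m(ewe')\,m(w)}{m(ew)\,m(we')}\right|\lesssim2^{-k}.$$
\end{enumerate}
\end{proposition}
\begin{proof}
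Consider a product $w=e_1\cdots e_N$ with ends $x,y$. Let $z_0=x,z_1,\dots,z_N=y$ be the points of its path at the ends of the factors. Taking Schur complements in $M$ at $z_1,z_2,\dots$ in turn gives $\log g_w(x,y)=\sum_{i=1}^N\phi_i$, where
$$\phi_i=\log g_{e_i}(z_{i-1},z_i)+\log\frac{\lambda^2}{4\det S_i}.$$
Here the second term is omitted for $i=N$, the number $\lambda$ belongs to the collision at $z_i$, and $S_i$ is the restriction of
$$\lambda I+K_{\bar e_i}(z_i,z_{i-1})+K_{e_{i+1}\cdots e_N}(z_i,y)$$
to the tangent plane at $z_i$. The eigenvalues of $S_i$ lie in $[1/2,3]$.

Suppose that two such products have the same factors $e_j$ for $|j-i|\le k$. On either side of $i$ we also allow that they instead agree all the way to a common end point. We claim that
\begin{equation}\label{local}
|\phi_i-\phi_i'|\lesssim\kappa^{k/4}.
\end{equation}
For $k=0$ this follows from Lemma \ref{Leg}(2). For $k\ge1$, apply Lemma \ref{LeQ} to the common subword. The junctions are sharp and $Q$ vanishes at a common end point. So the two values of $z_{i-1}$, $z_i$ and $\lambda$ differ by $O(\kappa^{k/2})$. In view of Lemma \ref{Leg}(2), it remains to compare the two functions $K_{e_{i+1}\cdots e_N}(\cdot,y)$. The two paths which start at a given point $z$ have initial velocities differing by $O(\kappa^{k/2})$, again by Lemma \ref{LeQ}. As functions of $z$ on a unit ball, these velocities have uniformly Lipschitz derivatives $-K$. By interpolation the derivatives differ by $O(\kappa^{k/4})$. This proves \eqref{local}.

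Let $u$ and $v$ be glued at the centre $b$, and put
$$Y=\log g_{uv}(x,y)-\log g_u(x,b)-\log g_v(b,y).$$
By \eqref{local}, the factor at distance $j$ from the junction contributes $O(\kappa^{j/4})$ to $Y$. So $Y=O(1)$. The end velocities of a block are within $C_d/\ell$ of fixed directions, and therefore Lemma \ref{Leg} gives $m(w)\approx g_w(x,y)$ for all $x,y$. This proves (1).

Now prescribe the last $k$ factors of $u$ and the first $k$ factors of $v$. By \eqref{local}, each contribution with $j\le k/2$ is then determined up to $O(\kappa^{k/8})$, and the others sum to $O(\kappa^{k/8})$. Hence $Y=Y_0+O(4^{-k})$, where $Y_0$ depends only on the prescribed factors. Moreover, the initial velocities for $(uv;x,y)$ and for $(u;x,b)$ differ by $O(4^{-k})$, and similarly at the other end. Lemma \ref{Leg} now gives
\begin{equation}\label{split}
m(uv)=e^{Y_0+O(4^{-k})}m^-(u)\,m^+(v),
\end{equation}
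where $m^-(u)=\int g_u(x,b)(v_0\cdot(x-c_0))_+\,dx$ and $m^+(v)=m^-(\bar v)$. For $k\ge2$, write the word in (2) as $w=w_1w_2$, with at least $\lfloor k/2\rfloor$ factors in each half. Apply \eqref{split} to $u\in\{w_1,ew_1\}$ and $v\in\{w_2,w_2e'\}$. Everything cancels except the errors. The case $k=1$ follows from (1).
\end{proof}

\section{The Poisson gas and its induced system}
\subsection{The gas}
From now on $\omega$ is a Poisson process of intensity $\rho$, with law $\bP$ and expectation $\bE$. We use the Mecke formula \cite{LP} freely. Let $\Omega$ be the space of pairs consisting of a configuration and a state, modulo translations. It carries the probability measure $P$ defined by
\begin{equation}\label{campbell}
\bE\int_{\{c\in U\}}f\,d\mu=\text{const}\cdot\operatorname{vol}(U)\int_\Omega f\,dP,\qquad U\subset\R^d .
\end{equation}
Under $P$, the centres other than $c_0$ form a Poisson process conditioned not to cover $q_0$. The free path $\tau_0$ is exponential with mean $c_d\ell$.

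As usual, orbits which meet a corner or a tangency form a null set, and $T$ preserves $P$. By recurrence $\sum\tau_k=\infty$ almost surely, so the flow is defined for all times. If $t_1$ is the first return time to a set $S$ and $f\ge0$, then Kac's formula gives
\begin{equation}\label{kac}
\int_S\sum_{0\le k<t_1}f\circ T^k\,dP\le\int f\,dP .
\end{equation}

\subsection{Cuts}
A clean index $n$ of a word is a \emph{cut} if every interior index $k>n$ is certified in $[n,\infty)$ and every interior index $k<n$ is certified in $(-\infty,n]$. The subword between two cuts is a block.

\begin{lemma}\label{Lecut}
For $N\ge2$,
$$P(\text{the indices $-N,\dots,N$ are clean and $0$ is not a cut})\le C_dN\Lambda^{-N}.$$
\end{lemma}
\begin{proof}
Let $\zeta_k$ be the smallest of $\lambda_k$, $\tau_k$ and the distance from $[q_k,q_{k+1}]$ to the balls other than $B(c_k),B(c_{k+1})$. For $s\le1$ we have
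\begin{equation}\label{clear}
P(\zeta_0<s)\le C_ds .
\end{equation}
This is clear for $\lambda_0$ and $\tau_0$. Given the flight, the centres at distance more than $1$ from it form a Poisson process. The expected number of them within distance $1+s$ is at most $C_d\rho s(1+\tau_0)$, and \eqref{clear} follows.

Let $r\ge2$. Suppose that $J_k(r)$ has at most $\Lambda^r$ indices and that $\zeta_{k-1},\zeta_k,\zeta_{k+1}\ge2\Lambda^{-r}$. Compare the orbit with any path of the subword indexed by $J_k(r)$. By Lemma \ref{LeQ}(1), all the terms from $Q_{k-1}^-$ to $Q_{k+1}^+$ have modulus at most $4\kappa^{r-1}$. By \eqref{mono}, the vectors $\delta q_{k-1},\delta q_k,\delta q_{k+1},\delta v_{k-1},\delta v_k$ have length at most $(8\kappa^{r-1}\Lambda^r)^{1/2}\le\frac12\Lambda^{-r}$. Hence $k$ is $r$-certified.

Let $S$ be the set where $0$ is sharp. On $S$, list the sharp indices as $(t_j)_{j\in\Z}$, with $t_0=0$. For $k\in(t_0,t_1]$ we have $J_k(r)\subset[t_{-r}-1,t_{r+1}+1]$. By \eqref{kac}, the number of indices in the last interval has integral at most $2r+4$ over $S$. By \eqref{kac} and \eqref{clear}, the number of $k\in[t_0,t_3)$ with $\zeta_k<2\Lambda^{-r}$ has integral at most $C_d\Lambda^{-r}$. Markov's inequality and the invariance of $P|_S$ under the return map give, for every $j$,
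$$P\big(S\cap\{\text{some $k\in(t_j,t_{j+1}]$ is not $r$-certified}\}\big)\le C_dr\Lambda^{-r}.$$
If $k\in(t_j,t_{j+1}]$ and $j\ge1$, then $J_k(j)\subset[0,\infty)$. On the event in the lemma $t_N=N$. So it suffices to take $r=j$, sum over $j\ge N$, and treat the past by time reversal.
\end{proof}

A \emph{port} is an ordered pair $\alpha=(b,a)$ such that $ab$ is an edge; we say that it is located at $b$. Let $\cF_\alpha$ be the set of words $c_0c_1\dots$ which begin with $ba$, in which every $k\ge1$ is certified, and which have infinitely many cuts. Let $\nu$ be the image of $\mu$ under the future itinerary, and put
$$h(\alpha)=\nu(\cF_\alpha).$$
By time reversal, $\nu$ is also the image of $\mu$ under the past itinerary $c_0c_{-1}\dots$.

Let $abc$ be clean. A two-sided word with $c_{-1}c_0c_1=abc$ has a cut at $0$, and infinitely many cuts in both directions, if and only if its past lies in $\cF_{(b,a)}$ and its future lies in $\cF_{(b,c)}$. By recurrence in $\Omega$, almost every orbit with a cut has infinitely many in both directions. List the cuts as $(s_i)_{i\in\Z}$, with $s_0=0$, and let $w_{i,j}$ be the subword from $s_i$ to $s_j$. With the convention $m(w_{i,i})=1$, define
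$$U_{ij}=\log\frac{m(w_{i,j})\,m(w_{i+1,j-1})}{m(w_{i+1,j})\,m(w_{i,j-1})},\qquad j\ge i+2 .$$
By Proposition \ref{prop1}, $|U_{ij}|\le C_02^{i-j}$ for a constant $C_0=C_0(d,\ell)$.

\begin{lemma}\label{Leprod}
Let $abc$ be clean.
\begin{enumerate}
\item On $\cF_{(b,a)}\times\cF_{(b,c)}$, the joint distribution of the past and the future under $\mu$ is $e^V\nu\otimes\nu$, where $V=\sum_{i<0<j}U_{ij}$.
\item If $u$ is a block which ends with $ab$, then $\nu(u\cF_{(b,c)})\approx m(u)\,h(b,c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a one-sided word, let $\sigma_k$ be the $k$-th index $n$ such that $c_0\dots c_n$ is a block, with $\sigma_k=\infty$ if there is none. The $\sigma_k$ are stopping times, and they are all finite on each $\cF_\alpha$. Stop both the past and the future at their $k$-th such time. This defines a filtration whose atoms shrink to points on the set in (1). If $u_k$ and $v_k$ are the stopped past and future, written in the order of time, then the two measures give the atom the masses $m(u_kv_k)$ and $m(u_k)m(v_k)$.

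For fixed $n$ and large $k$ we have $u_k=ew_{-n,0}$ and $v_k=w_{0,n}e'$, where $e$ and $e'$ are blocks. Two applications of Proposition \ref{prop1}(2), followed by telescoping, give
$$\log\frac{m(u_kv_k)}{m(u_k)m(v_k)}=\log\frac{m(w_{-n,n})}{m(w_{-n,0})m(w_{0,n})}+O(2^{-n})=\sum_{-n\le i<0<j\le n}U_{ij}+O(2^{-n}).$$
So the ratio of the masses tends to $e^V$, and (1) follows from the martingale convergence theorem. For (2), apply the same theorem to the measures $E\mapsto\nu(uE)$ and $\nu$. On the atoms their ratio is $m(uv_k)/m(v_k)\approx m(u)$.
\end{proof}

\subsection{The induced system}
We add auxiliary randomness, which has no effect on the motion. Given an orbit, join each pair of cuts $s_i,s_j$ with $j\ge i+2$ by a \emph{bond} with probability
$$1-\exp(-U_{ij}-C_02^{i-j}),$$
independently for different pairs. This rule commutes with the shift and with time reversal. Denote by $\hat\mu$ the resulting extension of $\mu$; the measure $P$ extends in the same way.

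A cut $s_k$ is \emph{free} if there is no bond with $i<k<j$. Given the orbit, the cut $s_0$ is free with probability $e^{-V-C_1}$, where $C_1=C_0\sum_{i<0<j}2^{i-j}$. Any two given cuts are both free with probability at least $e^{-4C_1}$.

For a port $\alpha=(b,a)$, define the \emph{trap}
$$\Delta_\alpha=\{c_{-1}c_0c_1=aba\text{ and $0$ is a free cut}\}.$$
Time reversal maps $\Delta_\alpha$ to itself. Let $\hat T$ be the first return map to $\Delta=\bigcup_\alpha\Delta_\alpha$. It is defined almost everywhere, by recurrence in the extension of $(\Omega,T,P)$.

\subsection{Holes in the induced system}
Mass passes from $\Delta_\alpha$ to $\Delta_\beta$ through the \emph{hole}
$$H_{\alpha\beta}=\Delta_\alpha\cap\hat T^{-1}\Delta_\beta .$$
Put $\pi(\alpha)=\hat\mu(\Delta_\alpha)$.

\begin{proposition}\label{prop2}
For almost every $\omega$ the following hold.
\begin{enumerate}
\item $\pi(\alpha)=e^{-C_1}h(\alpha)^2$. Under $\hat\mu$ conditioned on a trap of positive measure, the traps visited by $\hat T$ form a Markov chain with transition probabilities $p(\alpha,\beta)=\hat\mu(H_{\alpha\beta})/\pi(\alpha)$.
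\item $\hat\mu(H_{\alpha\beta})=\hat\mu(H_{\beta\alpha})$.
\item If $abc$ is clean, then
\begin{align*}
h(a,b)&\gtrsim m(ab)\,h(b,c),\\
\hat\mu(H_{(a,b)(b,a)})&\gtrsim m(ab)\,h(a,b)\,h(b,a),\\
\hat\mu(H_{(a,b)(c,b)})&\gtrsim m(abc)\,h(a,b)\,h(c,b)\qquad\text{if }a\ne c .
\end{align*}
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The probability that $0$ is free cancels the density in Lemma \ref{Leprod}(1). The bonds with $i\ge0$ have probabilities determined by the future, and those with $j\le0$ by the past. Therefore
$$\hat\mu|_{\Delta_\alpha}=e^{-C_1}\,\hat\nu_\alpha\otimes\hat\nu_\alpha ,$$
where $\hat\nu_\alpha$ is $\nu|_{\cF_\alpha}$ with bonds added. The earlier traps are determined by the first factor and the later traps by the second. So they are independent given the present trap. Since $\hat T$ preserves $\hat\mu$, this is the Markov property.

(2) The map $\hat T$ followed by time reversal preserves $\hat\mu$ and sends $H_{\alpha\beta}$ onto $H_{\beta\alpha}$.

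(3) The first bound is Lemma \ref{Leprod}(2), because $ab\,\cF_{(b,c)}\subset\cF_{(a,b)}$. For the other two, take a past in $\cF_{(a,b)}$ and a future in $ab\,\cF_{(b,a)}$, respectively in $abc\,\cF_{(c,b)}$. Require that the cuts at both ends of the block $ab$, respectively $abc$, be free. Such an orbit lies in the hole; in the last case the collision with $b$ is not in a trap since $a\neq c$. The two parts of Lemma \ref{Leprod} bound the measure of these orbits from below.
\end{proof}

\begin{remark}
By (2), $\pi(\alpha)/\pi(\beta)=p(\beta,\alpha)/p(\alpha,\beta)$ whenever the hole has positive measure. This is the counterpart of the relation between weights and holes in \cite{BV}. It says that the chain is the random walk on an electrical network, with energy
$$\cE(f)=\tfrac12\sum_{\alpha,\beta}\hat\mu(H_{\alpha\beta})\,(f(\alpha)-f(\beta))^2 .$$
We know nothing about the holes between distant traps. They can only increase $\cE$, and we shall need only lower bounds.
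\end{remark}

\section{The problem of the original system}
\subsection{The problem}
Condition $\omega$ so that no ball covers the origin, and start the particle there with a uniformly distributed direction. Let $\mathbb P$ be the resulting law and $q(t)$ the position at time $t$. The configuration seen from the particle, together with the velocity, evolves by a flow which preserves $\mathbb P$. This flow is the suspension of $(\Omega,T,P)$ with roof $\tau_0$. Our goal is to describe $q(t)$ as $t\to\infty$ with $\rho$ fixed.

With positive probability the origin is enclosed by overlapping balls. So a statement about escape can hold only on part of the space, which we now define.

Two edges are \emph{adjacent} if they have a common end at which their angle is at most $150^\circ$. This splits the edges into \emph{components}. A centre is a \emph{hub} if two of its edges form an angle in $[60^\circ,150^\circ]$. Any other edge at a hub is adjacent to one of these two, so all the edges at a hub lie in one component. At most one component has the property that its hubs have lower density greater than $1/2$ among all centres. Call it $\cC$, if it exists, and put
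$$\cD=\{\text{the orbit has a cut whose edges belong to }\cC\}.$$
This event is invariant under the dynamics and under rotations.

\subsection{Main result and the strategy of the proof}
\begin{theorem}\label{main}
For every $d\ge2$ there is $\rho_0>0$ such that the following hold for $0<\rho<\rho_0$.
\begin{enumerate}
\item $\mathbb P(\cD)>0$, and $\mathbb P(\cD)\to1$ as $\rho\to0$. The flow is ergodic on $\cD$, and $q(t)/t\to0$ almost surely on $\cD$.
\item If $d\ge3$, then $|q(t)|\to\infty$ almost surely on $\cD$.
\item The motion on $\cD$ is at least diffusive:
$$\lim_{\eps\to0}\ \limsup_{t\to\infty}\ \mathbb P\Big(\sup_{0\le s\le t}|q(s)|\le\eps\sqrt t\ \Big|\ \cD\Big)=0 .$$
\end{enumerate}
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item We find in most cubes of a lattice a \emph{well}: a finite set of balls which retains the particle for $n$ collisions with measure at least $\gamma^n$, where $\gamma$ does not depend on $\ell$.
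\item The loss $\Lambda^{-N}$ in Lemma \ref{Lecut} is much smaller than $\gamma^{2N}$. This gives a negative moment for the weights $h$ in a well, although they depend on the whole configuration.
\item We deduce that $\cE$ dominates the energy of a nearest-neighbour network on $\Z^d$ with integrable resistances.
\item We prove (2) and (3) for the Markov chain, and pull them back to the flow by Kac's formula and ergodicity.
\end{enumerate}

\section{Proof of Theorem \ref{main}}
We first prove four lemmas. Let $K\ge100$ be a constant, to be chosen in terms of $d$ before $\ell$ is taken large. Tile $\R^d$ by cubes of side $K\ell$, indexed by $z\in\Z^d$.

Two centres $a,b$ are \emph{linked} if there are centres $c,c'$ such that $ac,bc,ac',bc'$ are edges of length at most $200(|a-b|+\ell)$, the angles $cac'$ and $cbc'$ lie in $[60^\circ,150^\circ]$, and the angle $acb$ is at most $150^\circ$. Linked centres are hubs of the same component.

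\begin{lemma}\label{Lelink}
Fix $K$. As $\ell\to\infty$, the probability that $a$ and $b$ are linked in $\omega\cup\{a,b\}$ tends to $1$, uniformly for $10\le|a-b|\le3dK\ell$.
\end{lemma}
\begin{proof}
Put $R=|a-b|+\ell$. Choose orthogonal unit vectors $e,e'$, each at $45^\circ$ to $b-a$. Let $E,E'$ be the balls of radius $R$ centred at $a+100Re$ and $a+100Re'$. Any $c\in E$ and $c'\in E'$ satisfy the conditions on lengths and angles. Also $b$ is at distance more than $2$ from $[a,c]$, and $a$ from $[b,c]$.

Let $X$ be the number of centres $c\in E$ for which $ac$ and $bc$ are edges. Let $N(c)$ be the $2$-neighbourhood of $[a,c]\cup[b,c]$, so that $\rho\operatorname{vol}N(c)\le C_dK$. Then
$$\bE X=\rho\int_Ee^{-\rho\operatorname{vol}N(c)}dc\to\infty,\qquad
\bE X(X-1)\le\rho^2\int_{E^2}e^{-\rho\operatorname{vol}(N(c)\cup N(\tilde c))}dc\,d\tilde c .$$
Two tubes of radius $2$ whose axes form an acute angle $\theta$ overlap in volume at most $C_d/\theta$. Thus $\rho\operatorname{vol}(N(c)\cap N(\tilde c))\to0$ outside a vanishing fraction of the pairs. It follows that $\bE X^2\le(1+o(1))(\bE X)^2$, and so $\bP(X>0)\to1$. The same holds for $E'$.
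\end{proof}

Take two round regions of radius $\ell/10$ whose midpoints are $3\ell/2$ apart. They contain a Poisson number of centres, with mean $c_d\ell^{d-1}$. The number of edges between them has mean at least $c_d\ell^{2d-2}$ and second moment at most $C_d\ell^{4d-4}$. So with probability at least $p_d>0$ there are at most $C_d\ell^{d-1}$ centres and at least $c_d\ell^{2d-2}$ such edges. Deleting vertices of small degree one at a time, and then taking a connected piece, we obtain a graph in which all degrees are at least $c_*\ell^{d-1}$, where $c_*=c_*(d)>0$. We call such a graph a \emph{well}. Any two of its edges with a common end are adjacent.

By Lemma \ref{Lelink}, the expected number of unlinked pairs of centres in the $3^d$ cubes around $z$ is at most $\eta^2\ell^{2d-2}$, where $\eta\to0$ as $\ell\to\infty$. Call $z$ \emph{good} if its cube contains a well and there are at most $\eta\ell^{2d-2}$ such pairs, and \emph{bad} otherwise. A cube has room for $K/10$ independent attempts at a well. Hence
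\begin{equation}\label{bad}
\bP(z\text{ is bad})\le(1-p_d)^{K/10}+\eta .
\end{equation}
Goodness has a range of dependence in $\Z^d$ bounded in terms of $d$ alone.

In each good cube choose a well, and a port $\alpha_z$ on one of its edges, by a rule which commutes with lattice translations. Let $W_z$ be the $\mu$-measure of the set of states which have a cut at $0$ with both edges in this well.

\begin{lemma}\label{Lewell}
$\bE[W_z^{-2};\,z\text{ good}]<\infty$.
\end{lemma}
\begin{proof}
A word which follows $n$ edges of the well is a block, and all its interior indices are clean. For this block $M\le3$, $\lambda_k\ge1/2$ and $\tau_k\le2\ell$. By \eqref{gw} and Lemma \ref{Leg}(1), its measure is at least $(c_d\ell^{1-d})^n$. There are at least $(c_*\ell^{d-1})^n$ such words. So their total measure is at least $\gamma^n$, where $\gamma\in(0,1)$ depends only on $d$.

Take $n=2N+2$ and put the origin of time in the middle. Then $W_z\ge\gamma^{2N+2}-X_N$, where $X_N$ is the measure of the states with $c_0$ in the cube which belong to the event of Lemma \ref{Lecut}. By that lemma and \eqref{campbell}, $\bE X_N\lesssim N\Lambda^{-N}$. Hence
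$$\bP\big(z\text{ good},\ W_z<\tfrac12\gamma^{2N+2}\big)\lesssim N\Lambda^{-N}\gamma^{-2N},\qquad N\ge2 .$$
The lemma follows once $\Lambda>\gamma^{-6}$.
\end{proof}

We write $x\sim y$ for nearest neighbours in $\Z^d$.

\begin{lemma}\label{Ledetour}
If the probability in \eqref{bad} is small enough, there is a random map $\varphi$ from $\Z^d$ to the good sites, commuting with lattice translations, with the following property. For $x\sim y$, the sites $\varphi(x)$ and $\varphi(y)$ are joined by a nearest-neighbour path of good sites within distance $D_x$ of $x$, where the variables $D_x\ge1$ are stationary and have exponential tails. Moreover, $\bP(\varphi(0)=0)\to1$ as the probability in \eqref{bad} tends to $0$.
\end{lemma}
\begin{proof}
Consider the clusters of bad sites, with diagonal neighbours allowed. By the Peierls argument their diameters have exponential tails, with a rate that tends to infinity as the probability in \eqref{bad} tends to $0$. The \emph{fill} of a cluster $A$ is its union with the finite nearest-neighbour components of $\Z^d\setminus A$. Let $\partial A$ be the set of sites outside the fill which touch $A$, diagonally or not. These sites are good, and $\partial A$ is nearest-neighbour connected \cite{Ti}.

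The set of sites which belong to $A$ or touch it is nearest-neighbour connected and avoids every other cluster $A'$. So it lies entirely inside or entirely outside the fill of $A'$. In particular, two fills are nested or disjoint. The diameter of the largest fill containing a given site has an exponential tail, and the probability that there is such a fill tends to $0$ with \eqref{bad}.

If $x$ is in no fill, put $\varphi(x)=x$. Otherwise let $\varphi(x)$ be the lexicographically first site of $\partial A$, where $A$ has the largest fill containing $x$. In that case a neighbour $y$ of $x$ lies either in the same fill, or in $\partial A$ and in no fill. So $\varphi(x)$ and $\varphi(y)$ are joined within $\partial A$.
\end{proof}

\begin{lemma}\label{Leenergy}
There are stationary random variables $R_x>0$, with $\bE R_0<\infty$, such that for every function $f$ on the ports, the function $F(x)=f(\alpha_{\varphi(x)})$ satisfies
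$$\sum_{x}\sum_{y\sim x}\frac{(F(x)-F(y))^2}{R_x}\lesssim\cE(f).$$
\end{lemma}
\begin{proof}
Let $z\sim z'$ be good. Each of the two wells has at least $c_*\ell^{d-1}$ vertices and $\eta$ is small. So some vertex of one is linked to some vertex of the other. Consequently any two edges of these wells are joined by a chain of $O(1)$ adjacent edges of length $O(1)$.

By Proposition \ref{prop2}(3), the values of $h$ at all the ports on such chains are comparable. By Lemma \ref{Leprod}(1), $W_z\lesssim h(\alpha_z)^2$. By Proposition \ref{prop2}(3) again, $\alpha_z$ and $\alpha_{z'}$ are joined through $O(1)$ holes of measure $\gtrsim W_z$. Each hole is used for $O(1)$ pairs $z,z'$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{good}
\sum_{z\sim z'\text{ good}}W_z\,(f(\alpha_z)-f(\alpha_{z'}))^2\lesssim\cE(f).
\end{equation}

Put
$$R_x=D_x^{d+1}\sum_{z\text{ good},\ |z-x|\le D_x}W_z^{-1}.$$
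Lemmas \ref{Lewell} and \ref{Ledetour}, with the Cauchy--Schwarz inequality in each term, give $\bE R_0<\infty$. Applying the same inequality along the path from $\varphi(x)$ to $\varphi(y)$, we get
$$\frac{(F(x)-F(y))^2}{R_x}\le\sum_{z\sim z'\text{ good}}\frac{W_z\,(f(\alpha_z)-f(\alpha_{z'}))^2}{\max(1,|z-x|)^{d+1}} .$$
Sum over $x$ and $y$ and use \eqref{good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The wells at the sites $\varphi(x)$ all lie in one component. In a good cube, all but $C_d\eta\ell^{d-1}$ centres are linked to a vertex of the well. By the ergodic theorem for lattice translations, the hubs of this component have lower density at least $\bP(\varphi(0)=0)-o(1)$ as $\ell\to\infty$. For large $K$ this exceeds $1/2$, so the component is $\cC$. The definition of $\cC$ does not involve $K$. Since $K$ can be arbitrarily large, we obtain
\begin{equation}\label{hub}
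P(c_0\text{ is a hub of }\cC)\to1\qquad\text{as }\ell\to\infty .
\end{equation}
From now on one sufficiently large $K$ is fixed.

Fix an integer $n$. As $\ell\to\infty$, the first $n$ flights, in units of $\ell$, converge in law to the random flight with independent exponential lengths and independent scattering angles \cite{Ga,Sp}. Given these flights, the other centres form a Poisson process outside the region within distance $1$ of them. With probability tending to one, the $2$-neighbourhoods of distinct segments $[c_k,c_{k+1}]$ overlap in volume $o(\ell)$ and contain none of the other $c_j$. So the events that these neighbourhoods contain no further centre are asymptotically independent given the flights, with probabilities at least $e^{-C_d(1+\tau_k)/\ell}$.

Therefore the probability that five consecutive indices among the first $n$ are clean tends to $1$, if first $\ell\to\infty$ and then $n\to\infty$. By Lemma \ref{Lecut} with $N=2$, by \eqref{hub}, and by invariance of $P$, the middle one of any such five is a cut at a hub of $\cC$, outside an event whose probability tends to $0$ as $\ell\to\infty$. Thus $P(\cD)\to1$. Since $\tau_0$ is exponential,
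$$\mathbb P(\cD^c)=\frac{\int_{\cD^c}\tau_0\,dP}{\int\tau_0\,dP}\le\sqrt{2P(\cD^c)}\to0 .$$
Ergodicity is Lemma \ref{Leerg}. It implies that $q(t)/t$ converges almost surely on $\cD$ to the mean velocity on $\cD$. This is zero by rotation invariance.

\smallskip
(2) For $d\ge3$, the lattice $\Z^d$ carries a deterministic unit flow $\theta$ from $0$ to infinity with $\sum\theta(x,y)^2<\infty$ \cite[Chapter 2]{LyP}. Then $Z=\sum\theta(x,y)^2R_x$ has finite mean, so it is almost surely finite. If $f$ has finite support, then so has $F$, because $D_x\le|x|/2$ for all but finitely many $x$. Summation by parts and Lemma \ref{Leenergy} give
$$f(\alpha)^2=\Big(\tfrac12\sum_{x}\sum_{y\sim x}\theta(x,y)(F(x)-F(y))\Big)^2\lesssim Z\,\cE(f),\qquad\alpha=\alpha_{\varphi(0)} .$$
By the Dirichlet principle, the effective conductance from $\alpha$ to infinity is positive. So the chain of Proposition \ref{prop2} is transient at $\alpha$. In other words, almost every point of $\Delta_\alpha$ makes a last visit to $\Delta_\alpha$.

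Let $Y\subset\Delta_\alpha$ be the set of points which never return. The sets $T^nY$, $n\ge0$, are disjoint. Let $E$ be the set of states whose next flight meets a given ball in $\R^d$. It has finite measure, since such a flight either starts in that ball or crosses its boundary. Hence
$$\sum_{n\ge0}\hat\mu(Y\cap T^{-n}E)\le\mu(E)<\infty .$$
So almost every orbit through $\Delta_\alpha$ meets each bounded set during finitely many flights only. These orbits lie in $\cD$, and $\pi(\alpha)>0$. By \eqref{campbell}, the invariant event $\{|q(t)|\to\infty\}$ has positive probability within $\cD$. Ergodicity finishes the proof of (2).

\smallskip
(3) Let $\eps\in(0,1)$, let $n$ be large, and put $s=1-\eps/n^2$. Let $G$ be an independent random time which equals $j\ge0$ with probability $(1-s)s^j$. Let $\mathcal B$ be the set of ports of positive weight located in the cubes $z\in[-3n,3n]^d$. Let $f(\alpha)$ be the probability that the chain started at $\alpha$ is in $\mathcal B$ at all the times $0,\dots,G$. Then $f=0$ off $\mathcal B$, and $f=1-s+s\,pf$ on $\mathcal B$. Hence $f-pf\le1-s$ on $\mathcal B$, and
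$$\bE\,\cE(f)=\bE\sum_\alpha\pi(\alpha)f(\alpha)\,(f-pf)(\alpha)\le\frac{\eps}{n^2}\,\bE\,\pi(\mathcal B)\lesssim\eps\,n^{d-2}.$$

For $x\in[-n,n]^d$, sum the increments of $F$ in the first coordinate direction from $x$ to the hyperplane $x_1=5n$. At the last point $F$ vanishes with probability tending to $1$. Each lattice edge is used by at most $2n+1$ points $x$. The Cauchy--Schwarz inequality and Lemma \ref{Leenergy} give
\begin{equation}\label{avg}
\bE\sum_{x\in[-n,n]^d}F(x)\lesssim n\,(n^d\,\bE R_0)^{1/2}\,(\bE\,\cE(f))^{1/2}+o(n^d)\lesssim(\sqrt\eps+o(1))\,n^d .
\end{equation}
Let $f_n(\alpha)$ be the probability that the chain stays within distance $n+2$ of the location of $\alpha$ until time $G$. If $x\in[-n,n]^d$ and $\varphi(x)=x$, then $f_n(\alpha_x)\le F(x)$. By \eqref{avg} and stationarity,
\begin{equation}\label{stay}
\bE[f_n(\alpha_0);\,\varphi(0)=0]\lesssim\sqrt\eps+o(1).
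\end{equation}

We now return to real time. Let $S(n,A)\subset\Omega$ be the set of states whose orbit stays within distance $n$ of its starting point until time $An^2$. Define a measure on $\Omega$ by
$$P'(E)=\bE[\hat\mu(\Delta_{\alpha_0}\cap E);\,\varphi(0)=0].$$
It is nonzero and is carried by $\cD$. By \eqref{campbell}, $P'\lesssim P$. By \eqref{kac} with $f=\tau_0$, applied to $\Delta$, the real time taken by $G$ steps of $\hat T$ has integral $O(n^2/\eps)$ over these traps. Also $\pi\le C_d$. So \eqref{stay} and Markov's inequality give
$$\limsup_{n\to\infty}P'(S(n,A))\lesssim\sqrt\eps+\frac1{\eps A}.$$
Choose $B\subset\cD$ with $P(B)>0$ on which $dP'/dP$ is bounded away from zero. Taking $\eps=A^{-1/2}$, we find that $\limsup_nP(B\cap S(n,A))\to0$ as $A\to\infty$.

Finally, fix $t_0$. Suppose that an orbit has a collision in $B$ before time $t_0$, and that it stays within distance $n/2$ of the origin until time $t_0+An^2$. Then that collision lies in $B\cap S(n,A)$. The $\mathbb P$-expected number of such collisions before time $t_0$ is $t_0P(B\cap S(n,A))/\int\tau_0\,dP$. Therefore
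\begin{multline*}
\limsup_{A\to\infty}\ \limsup_{n\to\infty}\ \mathbb P\Big(\cD\cap\Big\{\sup_{0\le s\le t_0+An^2}|q(s)|\le n/2\Big\}\Big)\\
\le\mathbb P\big(\cD\cap\{\text{no collision in $B$ before time }t_0\}\big).
\end{multline*}
By ergodicity the right side tends to $0$ as $t_0\to\infty$. This proves (3).
\end{proof}

\section{Appendix}
We prove ergodicity by Hopf's argument. The graph of adjacent edges takes the place of chains of stable and unstable manifolds.

\begin{lemma}\label{Lehopf}
Let $A\subset\cD$ be $T$-invariant. Then $1_A$ agrees almost everywhere with a function of the configuration and the future itinerary. It also agrees almost everywhere with a function of the configuration and the past itinerary.
\end{lemma}
\begin{proof}
Almost every orbit in $\cD$ visits the set $S$ where $0$ is sharp infinitely often. Take two orbits in the same configuration with the same future itinerary, and suppose that it has infinitely many sharp indices. By Lemma \ref{LeQ}(1), $Q_k^\pm\to0$ as $k\to\infty$. By \eqref{mono}, $\delta q_k$ and $\delta v_k$ tend to $0$ along the sharp indices.

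Let $f$ be a bounded function on $S$ which is uniformly continuous in $(q,v)$, uniformly over the configurations seen from $c_0$. Its Birkhoff limit for the return map to $S$ is then the same for the two orbits. Such functions are dense in $L^1(S)$, and the Birkhoff limit is a contraction of $L^1(S)$ which fixes $1_{A\cap S}$. This proves the first statement. The second follows by time reversal.
\end{proof}

\begin{lemma}\label{Leerg}
The map $T$, and hence the flow, is ergodic on $\cD$.
\end{lemma}
\begin{proof}
Let $A\subset\cD$ be invariant, and fix a typical $\omega$. The component $\cC$ contains a well with $W_z>0$. By Proposition \ref{prop2}(3), $h$ is positive at every port of $\cC$.

Let $abc$ be clean, with edges in $\cC$. By Lemma \ref{Leprod}(1), $\mu$ is equivalent to a product measure on $\cF_{(b,a)}\times\cF_{(b,c)}$. By Lemma \ref{Lehopf}, $1_A$ is a function of either factor alone. So it is almost everywhere constant on this set.

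Taking $c=a$ defines a constant $\chi(b,a)$, which is the value of $1_A$ both for pasts and for futures in $\cF_{(b,a)}$. Taking general $c$ then gives $\chi(b,a)=\chi(b,c)$. The hole $H_{(a,b)(b,a)}$ has positive measure and $A$ is invariant, so $\chi(a,b)=\chi(b,a)$. Hence $\chi$ is constant on $\cC$.

Its value is a translation invariant function of $\omega$, and so it is almost surely constant. Every orbit in $\cD$ has a cut with edges in $\cC$. Therefore $A$ is either null or of full measure in $\cD$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} R. Aimino and C. Liverani, \emph{Deterministic walks in random environment}, Ann. Probab. 48 (2020), 2212--2257.
\bibitem{BV} W. Bahsoun and S. Vaienti, \emph{Metastability of certain intermittent maps}, arXiv:1105.0538.
\bibitem{Be} H. Berbee, \emph{Chains with infinite connections: uniqueness and Markov representation}, Probab. Theory Related Fields 76 (1987), 243--253.
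\bibitem{BBS} C. Boldrighini, L. A. Bunimovich and Ya. G. Sinai, \emph{On the Boltzmann equation for the Lorentz gas}, J. Stat. Phys. 32 (1983), 477--501.
\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. 78 (1981), 479--497.
\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998), 695--708.
\bibitem{CLS} G. Cristadoro, M. Lenci and M. Seri, \emph{Recurrence for quenched random Lorentz tubes}, Chaos 20 (2010), 023115.
\bibitem{DL} M. F. Demers and C. Liverani, \emph{Projective cones for sequential dispersing billiards}, Comm. Math. Phys. 401 (2023), 841--923.
\bibitem{DSV} D. Dolgopyat, D. Sz\'asz and T. Varj\'u, \emph{Limit theorems for locally perturbed planar Lorentz processes}, Duke Math. J. 148 (2009), 459--499.
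\bibitem{Ga} G. Gallavotti, \emph{Divergences and the approach to equilibrium in the Lorentz and the wind-tree models}, Phys. Rev. 185 (1969), 308--322.
\bibitem{GHW} C. Gonz\'alez-Tokman, B. R. Hunt and P. Wright, \emph{Approximating invariant densities of metastable systems}, Ergodic Theory Dynam. Systems 31 (2011), 1345--1361.
\bibitem{GMV} G. R. Grimmett, M. V. Menshikov and S. E. Volkov, \emph{Random walks in random labyrinths}, Markov Process. Related Fields 2 (1996), 69--86.
\bibitem{La} S. P. Lalley, \emph{Regenerative representation for one-dimensional Gibbs states}, Ann. Probab. 14 (1986), 1262--1271.
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{Le1} M. Lenci, \emph{Aperiodic Lorentz gas: recurrence and ergodicity}, Ergodic Theory Dynam. Systems 23 (2003), 869--883.
\bibitem{Le2} M. Lenci, \emph{Typicality of recurrence for Lorentz gases}, Ergodic Theory Dynam. Systems 26 (2006), 799--820.
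\bibitem{LW} C. Liverani and M. P. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported 4 (1995), 130--202.
\bibitem{LT} C. Lutsko and B. T\'oth, \emph{Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys. 379 (2020), 589--632.
\bibitem{LyP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.
\bibitem{Sp} H. Spohn, \emph{The Lorentz process converges to a random flight process}, Comm. Math. Phys. 60 (1978), 277--290.
\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013), 475--480.
\bibitem{Yo} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998), 585--650.
\end{thebibliography}
\end{document}
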